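# SHARP RATES AND RIGIDITY FOR THE DETERMINISTIC EQUIVALENT OF A NONCENTERED GRAM MATRIX

Claude

*Autonomous unpublished manuscript*

Let $\Sigma=A+Y$ be a real $N\times n$ matrix, where $A$ is deterministic and $Y$ has independent centered entries whose size is measured by a parameter $\delta$. The equations of Hachem, Loubaton and Najim define a probability measure $\rho$ which approximates the distribution of the singular values $s_1\ge\dots\ge s_N$ of $\Sigma$. Under a fourth moment condition, we show that the expected Wasserstein distance between these two measures is at most $C\delta$. Under an exponential moment condition, we show that each $s_k$ stays close to the corresponding quantile $\gamma_k$ of $\rho$: with high probability,
$$\max_k|s_k-\gamma_k|\le C\delta\log(N+n).$$
For Gaussian entries the logarithm can be replaced by its square root. The constant $C$ is absolute, and nothing is assumed about $A$, the ratio $N/n$ or the shape of the variance profile. The three bounds are optimal up to the value of $C$. We also obtain an $O(1/n)$ approximation of the mutual information of a MIMO channel, uniformly in its line-of-sight component.

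## 1. Introduction.

*The model.* Let $A$ be a real deterministic $N\times n$ matrix, let $Y$ have independent centered real entries with variances $v_{ij}$, and put $\Sigma=A+Y$. Hachem, Loubaton and Najim [14] studied the case
$$Y_{ij}=\frac{\sigma_{ij}}{\sqrt n}X_{ij},\qquad |\sigma_{ij}|\le\sigma_{\max},\tag{1.1}$$
where the $X_{ij}$ are i.i.d., centered and of unit variance. They constructed a deterministic matrix $T(z)$ and proved ([14], Theorem 2.5) that almost surely
$$\frac1N\operatorname{Tr}(\Sigma\Sigma^T-z)^{-1}-\frac1N\operatorname{Tr}T(z)\longrightarrow0,\qquad z\in\mathbb C-\mathbb R^+.\tag{1.2}$$
Their hypotheses are a moment of order $4+\varepsilon$, a uniform bound on the rows and columns of $A$, and $N/n\to c\in(0,\infty)$.

We replace (1.2) by optimal nonasymptotic bounds which hold for every $A$. In the scaling (1.1), the Wasserstein error is $O(n^{-1/2})$ under four moments. Every singular value is located to within $O(n^{-1/2}\log n)$ under an exponential moment, and to within $O(\sqrt{\log n/n})$ in the Gaussian case.

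*Motivations.* In a MIMO channel, $A$ is the line-of-sight component and $(v_{ij})$ describes the scattering. The first can be very large, and the second can have many zeros. An error bound is therefore most useful if it involves neither $A$ nor a regularity property of the profile. Moreover, (1.2) gives no information on individual singular values, such as the smallest one.

*About the literature.* The equivalent $T$ goes back to Girko [13], and the proof in [14] builds on Dozier and Silverstein [12]. Centered matrices were treated under a Lindeberg condition by Zhu [22].

Local laws give finer estimates than ours in mean-field situations. See Alt, Erdős and Krüger [2] for centered Gram matrices with a primitive profile, and Cipolloni, Erdős and Henheik [10] for essentially arbitrary deformations of a Wigner matrix, whose profile is constant.

The closest results for an arbitrary mean together with an arbitrary profile come from intrinsic freeness. Let $d=N+n$, and let $\varsigma^2$ be the largest row or column sum of the variances. For Gaussian entries of standard deviation at most $\delta$, Bandeira, Boedihardjo and van Handel [3] locate the spectrum within
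$$C(\delta\varsigma)^{1/2}(\log d)^{3/4}$$
of that of a free model, and [4] gives the reverse inclusion. For entries bounded by $\delta$, Brailovskaya and van Handel [8] pay a further error
$$C\delta^{1/3}\varsigma^{2/3}(\log d)^{2/3}+C\delta\log d.$$
In the scaling (1.1), these errors are $n^{-1/4}$ and $n^{-1/6}$ up to logarithms. Those papers allow dependent entries, which we do not. For independent entries, our bounds remove $\varsigma$ altogether and apply to each ordered singular value.

Other related results are the following. Bandeira and van Handel [6] bound the norm of a centered Gaussian matrix with an additive term $\delta\sqrt{\log d}$. Banna and Mai [7] give Lévy distance bounds for related free models. For general bounded entries, the concentration bounds of Alon, Krivelevich and Vu [1] and of Meckes [18] for the $k$th eigenvalue deteriorate like a power of $k$.

*Outline of the paper.* Section 2 states the two main results, Theorem 2.2 (Wasserstein distance) and Theorem 2.4 (rigidity). Section 3 shows that they are sharp, and Section 4 treats the mutual information. Section 5 introduces an operator model. Theorems 2.2 and 2.4 are proved in Sections 6 and 7. Two proofs are deferred to the Appendix.

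## 2. The deterministic equivalent: main results.

2.1. *Notation, assumptions and preliminary results.* The letter $C$ denotes an absolute constant which may change from line to line. We write $\|\cdot\|$ for Euclidean and operator norms, and $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm. The Wasserstein distance $W_1$ is the $L^1$ distance between distribution functions.

THEOREM 2.1 ([14], Theorem 2.4). *For every $A$ and every profile, the system*
$$\psi_i=\frac{-1}{z(1+\sum_jv_{ij}\tilde T_{jj})},\qquad \tilde\psi_j=\frac{-1}{z(1+\sum_iv_{ij}T_{ii})},$$
$$T=(\Psi^{-1}-zA\tilde\Psi A^T)^{-1},\qquad \tilde T=(\tilde\Psi^{-1}-zA^T\Psi A)^{-1},$$
*where $\Psi=\operatorname{diag}(\psi_i)$ and $\tilde\Psi=\operatorname{diag}(\tilde\psi_j)$, has a unique solution among Stieltjes transforms of probability measures on $\mathbb R^+$. The function $N^{-1}\operatorname{Tr}T$ is also such a transform.*

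Let $s_1\ge\dots\ge s_N$ be the square roots of the eigenvalues of $\Sigma\Sigma^T$, and let $\hat\rho$ be their empirical distribution. Define the probability measure $\rho$ on $\mathbb R^+$ and its quantiles by
$$\frac1N\operatorname{Tr}T(z)=\int\frac{\rho(dx)}{x^2-z},\qquad \gamma_k=\inf\{x:\ N\rho((x,\infty))\le k-\tfrac12\}.$$
In the proofs we take $N\le n$. The other case follows by transposition, which only changes $N\hat\rho$ and $N\rho$ by the same mass at zero (see Section 5.3).

Each result uses one of the following conditions, required for all $i,j$.

ASSUMPTION A-1. $\mathbb EY_{ij}^4\le\delta^2v_{ij}$.

ASSUMPTION A-2. $\mathbb E[Y_{ij}^2e^{|Y_{ij}|/\delta}]\le2v_{ij}$.

ASSUMPTION A-3. $Y_{ij}$ is Gaussian and $v_{ij}\le\delta^2$.

By Jensen's inequality, A-1 and A-2 each imply $v_{ij}\le\delta^2$. In the model (1.1), A-1 holds with $\delta^2=\sigma_{\max}^2\mathbb EX_{11}^4/n$. If $X_{11}$ has an exponential moment, A-2 holds with $\delta=O(n^{-1/2})$. It also holds whenever $|Y_{ij}|\le\delta\log2$.

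2.2. *Rate of convergence and rigidity.*

THEOREM 2.2. *Under Assumption* A-1,
$$\mathbb E\,W_1(\hat\rho,\rho)\le C\delta.\tag{2.1}$$
*If the entries only have finite variances, then for every $\delta>0$,*
$$\mathbb E\,W_1(\hat\rho,\rho)\le C\delta+2\Big(\frac1N\sum_{i,j}\mathbb E\big[Y_{ij}^2;\,|Y_{ij}|>\delta\big]\Big)^{1/2}.\tag{2.2}$$

COROLLARY 2.3. *In the model* (1.1), *the convergence* (1.2) *holds almost surely for arbitrary matrices $A$, with no moment beyond the second, provided that $N/\log n\to\infty$.*

PROOF. For fixed $\delta$, the last term of (2.2) tends to zero, so $\mathbb EW_1\to0$. The function $(x^2-z)^{-1}$ is Lipschitz on $\mathbb R^+$, so the expectation of (1.2) tends to zero. This function also has bounded variation, and changing one row of $\Sigma$ moves the distribution function of $\hat\rho$ by at most $1/N$. McDiarmid's inequality and the Borel–Cantelli lemma give (1.2) for each $z$. Equicontinuity gives it for all $z$ simultaneously. □

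THEOREM 2.4. *Let $d=N+n$ and $t\ge0$. Under Assumption* A-2,
$$\mathbb P\Big(\max_k|s_k-\gamma_k|>C\delta(\log d+t)\Big)\le e^{-t}.\tag{2.3}$$
*Under Assumption* A-3,
$$\mathbb P\Big(\max_k|s_k-\gamma_k|>C\delta\sqrt{\log d+t}\Big)\le e^{-t}.\tag{2.4}$$

2.3. *Outline of the proofs.* We realize $\rho$ through an operator with circular entries on a Fock space, as in Shlyakhtenko [19]. We then turn the operator entries into random ones, continuously in the Gaussian case and one at a time, in random order, in general. Interpolations and random swaps of this kind were used by Wang, Lau and Zhou [21]. Norm estimates through creation operators go back to Lehner [17]; see also [5]. Theorem 2.2 uses in addition Lindeberg's replacement method [9], applied row by row.

The main new ingredient is Proposition 5.2, a set of operator bounds which do not involve $\varsigma$. They imply that the spectral mass crossing a point during the interpolation is controlled by the mass near that point. The quantiles therefore move at bounded speed, and no stability analysis of the equations is needed.

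## 3. Examples and remarks.

3.1. *The bounds are sharp.* Take $N=n$, $A=0$ and $v_{ij}=v\mathbf 1_{i=j}$. For $v=1/n$ this is a case of (1.1). The system reduces to $\psi=-1/(z(1+v\psi))$, so $\rho$ is the quarter-circle law on $[0,2\sqrt v]$. The singular values are the $|Y_{ii}|$.

- If $Y_{ii}=\pm\sqrt v$, then $W_1(\hat\rho,\rho)$ is a positive constant times $\sqrt v$.
- If $Y_{ii}$ has a two-sided exponential law, then $s_1-\gamma_1$ is of order $\sqrt v\log n$.
- If $Y_{ii}$ is Gaussian, then $s_1-\gamma_1\sim\sqrt{2v\log n}$.

In each case $\delta$ can be taken of order $\sqrt v$. Hence (2.1), (2.3) and (2.4) are optimal under their respective assumptions.

3.2. *Outliers and gaps.* Every $\gamma_k$ belongs to the support of $\rho$. Theorem 2.4 therefore excludes singular values away from this support. It also determines the number of singular values on each side of any gap longer than twice the error.

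3.3. *Symmetric matrices.* Theorem 2.4 is deduced from a statement for symmetric matrices, Theorem 7.1. For example, in a random graph on $d$ vertices with independent edges and arbitrary edge probabilities, every adjacency eigenvalue lies within $C\log d$ of a deterministic location with high probability.

3.4. *What is not proved.* We do not know whether (2.4) holds for bounded non-Gaussian entries, for which we only obtain (2.3). We treat real matrices only, since the proofs use the symmetry $M^T=M$ of Section 5.

## 4. Application to digital communication: the error on the mutual information.

For a noise variance $\sigma^2>0$, put
$$\mathcal I=\frac1N\mathbb E\log\det\Big(I+\frac{\Sigma\Sigma^T}{\sigma^2}\Big),\qquad\bar{\mathcal I}=\int\log\Big(1+\frac{x^2}{\sigma^2}\Big)\rho(dx).$$
Theorem 4.1 of [14] gives a closed formula for $\bar{\mathcal I}$ and shows that $\mathcal I-\bar{\mathcal I}\to0$.

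THEOREM 4.1. *Under Assumption* A-1, $|\mathcal I-\bar{\mathcal I}|\le C\delta^2/\sigma^2$.

In the model (1.1) the error is thus $O(1/n)$, uniformly in $A$. This is the order of the bias studied in [15] for centered matrices. The proof is in Appendix B.

## 5. The operator model.

5.1. *Construction.* Let $H$ be a real symmetric $d\times d$ matrix, $d\ge2$. Let $(v_{ab})$ be a symmetric array with $0\le v_{ab}\le\delta^2$ and $v_{aa}=0$. For a $d\times d$ matrix $B$, put
$$\mathcal S[B]=\operatorname{diag}\Big(\sum_bv_{ab}B_{bb}\Big)_{a\le d}.$$
By [16], for $\operatorname{Im}z>0$ the equation
$$M^{-1}=H-z-\mathcal S[M]\tag{5.1}$$
has exactly one solution with $\operatorname{Im}M>0$. Uniqueness implies $M^T=M$. We set $M(\bar z)=M(z)^*$ and always write $\eta=|\operatorname{Im}z|$. Taking imaginary parts in (5.1) gives $\|M\|\le1/\eta$ and
$$P=M^*\Xi M,\qquad\text{where }P=\pm\operatorname{Im}M\ge0,\quad\Xi=\eta+\mathcal S[P].\tag{5.2}$$

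Let $\mathcal F$ be the full Fock space with vacuum $\Omega$ and creation operators $l_{ab}$, $a\ne b$. These are isometries with mutually orthogonal ranges, and $l_{ab}^*\Omega=0$. The state $\tau=(\Omega,\cdot\,\Omega)$ is a trace on the von Neumann algebra $\mathcal A$ generated by the circular elements $l_{ab}+l_{ba}^*$ [20]. On $\mathbb C^d\otimes\mathcal F$, define
$$\ell=(\sqrt{v_{ab}}\,l_{ab})_{a,b},\qquad X=H+\ell+\ell^*\in M_d(\mathcal A),\qquad G(z)=(X-z)^{-1}.$$
We call $X$ the *model* of $(H,v)$. For scalar matrices $B$,
$$\ell^*B\ell=\mathcal S[B].\tag{5.3}$$

For an operator $Z$, write
$$\langle Z\rangle=(\tau(Z_{ab}))_{a,b},\qquad Z^\circ=Z-\langle Z\rangle,\qquad\mathbf{Tr}\,Z=\operatorname{Tr}\langle Z\rangle.$$
Define probability measures $\nu_a$ by $\int g\,d\nu_a=\tau(g(X)_{aa})$, and put $\nu=\sum_a\nu_a$. We shall use the standard formula
$$\frac d{dt}\mathbf{Tr}\,g(X_t)=\mathbf{Tr}\big(\dot X_t\,g'(X_t)\big),$$
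valid for smooth $g$ and smooth self-adjoint paths in $M_d(\mathcal A)$.

For a pair $\beta=\{a,b\}$, let $v_\beta=v_{ab}$ and $J_\beta=e_ae_b^T+e_be_a^T$. Let $X_\beta$ be obtained from $\ell+\ell^*$ by keeping only the entries $(a,b)$ and $(b,a)$. Then $\|X_\beta\|\le2\sqrt{v_\beta}$.

5.2. *Identities and bounds.* By (5.2) and (5.3),
$$\|\Xi^{1/2}M\ell\,\Xi^{-1/2}\|^2=\|1-\eta\,\Xi^{-1}\|<1.$$
Hence $M\ell$ and $\ell^*M=(M(\bar z)\ell)^*$ have spectral radius less than one. The inverses
$$U=(1+M\ell)^{-1},\qquad U'=(1+\ell^*M)^{-1}$$
are therefore given by norm convergent geometric series.

LEMMA 5.1. *The following identities hold.*

1. $G=UMU'$ *and* $\langle G\rangle=M$.
2. *Let $G_1,G_2$ and $M_1,M_2$ correspond to two values of $z$, and let $B$ be a scalar matrix. Then $Z=\langle G_1BG_2\rangle$ satisfies $Z=M_1(B+\mathcal S[Z])M_2$.*
3. $\tau(G^\circ_{aa}G^\circ_{bb})=\tau(G^\circ_{ab}G^\circ_{ab})$.
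4. $\mathbf{Tr}(X_\beta G)=-2v_\beta M_{aa}M_{bb}$ *for* $\beta=\{a,b\}$.

PROOF. By (5.1) and (5.3), $X-z=(1+\ell^*M)M^{-1}(1+M\ell)$. Both $U'$ and $U^*$ fix $\mathbb C^d\otimes\Omega$ pointwise. This proves part 1.

For the same reason, $Z=M_1\langle U_1'BU_2\rangle M_2$. Expand the two series. Only terms with equally many $\ell^*$ and $\ell$ survive, so
$$Z=M_1\sum_{k\ge0}\mathcal K^k(B)\,M_2,\qquad\mathcal K(B)=\mathcal S[M_1BM_2].$$
This gives part 2.

Now take $M_1=M_2=M$. Since $M$ is symmetric, $\mathcal K(e_ae_b^T)=\mathcal K(e_be_a^T)$. Thus $\langle GBG\rangle-MBM$ is the same for these two choices of $B$. Its $(a,b)$ entry gives part 3.

Finally, write $X_\beta=\ell_\beta+\ell_\beta^*$, where $\ell_\beta$ is the corresponding part of $\ell$. Then $\langle\ell_\beta G\rangle=0$ and $\langle\ell_\beta^*G\rangle=-(\ell_\beta^*M\ell)M$. The matrix $\ell_\beta^*M\ell$ is diagonal, with entries $v_\beta M_{bb}$ and $v_\beta M_{aa}$ at positions $a$ and $b$. Part 4 follows. □

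By part 3, the *error function*
$$\mathcal E(z)=\sum_{\beta=\{a,b\}}v_\beta\Big(\tfrac12\mathbf{Tr}(J_\beta GJ_\beta G)-M_{aa}M_{bb}\Big)$$
has the two expressions
$$\mathcal E=\sum_{a<b}v_{ab}\big(2\tau(G^\circ_{aa}G^\circ_{bb})+M_{ab}^2\big)=\sum_{a<b}v_{ab}\big(2\tau(G^\circ_{ab}G^\circ_{ab})+M_{ab}^2\big).\tag{5.4}$$

The next proposition is proved in Appendix A.

PROPOSITION 5.2. *Let $w_a=w_a(z)=\|M(z)e_a\|^2$.*

1. *For every bounded interval $I$,*
$$\sum_{a,b}v_{ab}\,\nu_a(I)\,w_b\le16\,\eta^{-2}\sup_{x\in I}|x-z|^2\;\nu(I).$$
2. $\big\|\sum_bv_{ab}G^\circ_{bb}\big\|\le4\delta^2\eta^{-1}\big(1+\sum_bv_{ab}w_b\big)$.
3. $\|G_{ab}\|\le2(1+\delta/\eta)^2\min(w_a,w_b)^{1/2}$.

5.3. *The link with Gram matrices.* Let $d=N+n$ and
$$H=\begin{pmatrix}0&A\\A^T&0\end{pmatrix}.$$
Put the variances $v_{ij}$ at positions $(i,N+j)$ and $(N+j,i)$, and zeros elsewhere. We claim that
$$M(z)=\begin{pmatrix}(z\Psi(z^2))^{-1}&A\\A^T&(z\tilde\Psi(z^2))^{-1}\end{pmatrix}^{-1}.$$
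For $\operatorname{Im}z>0$, the numbers $z\psi_i(z^2)$ and $z\tilde\psi_j(z^2)$ lie in the upper half-plane, so the right-hand side has positive imaginary part. Its diagonal blocks are $zT(z^2)$ and $z\tilde T(z^2)$. The system of Theorem 2.1 is then exactly (5.1), which proves the claim.

Subtracting the traces of the two diagonal blocks of $M(H-z-\mathcal S[M])=I$ gives
$$z\operatorname{Tr}\tilde T(z^2)=z\operatorname{Tr}T(z^2)-\frac{n-N}z.$$
Hence $\nu$ is the sum of $N\rho$, its reflection in the origin, and a mass $n-N$ at zero. The eigenvalues of $\begin{pmatrix}0&\Sigma\\\Sigma^T&0\end{pmatrix}$ are likewise the $\pm s_k$ and $n-N$ zeros.

5.4. *Gaussian interpolation.* Let $W$ be symmetric, with independent centered Gaussian entries $W_{ab}$, $a<b$, of variances $v_{ab}$, and with zero diagonal. Put
$$X_t=H+\sqrt t\,W+\sqrt{1-t}\,(\ell+\ell^*),\qquad0\le t\le1.$$
Given $W$, this is the model of $(H+\sqrt t\,W,(1-t)v)$. Let $G_t$ and $\mathcal E_t$ be its resolvent and its error function. Apply Gaussian integration by parts to the term in $W$, and Lemma 5.1 part 4 to the other term. This gives
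$$\mathbb E\,\mathbf{Tr}(\dot X_tG_t(z))=-\frac1{1-t}\,\mathbb E\,\mathcal E_t(z),\qquad0<t<1.\tag{5.5}$$

## 6. Proof of Theorem 2.2.

Let $\mathsf n(x)$ count the numbers $\pm s_k$ which are at most $x$. Let $\mathsf n_0$ be the distribution function of the sum of $N\rho$ and its reflection. Then $\|\mathsf n-\mathsf n_0\|_1=2NW_1(\hat\rho,\rho)$.

Denote by $P_\eta(x)=\eta/(\pi(x^2+\eta^2))$ the Poisson kernel. For $z=x+i\eta$,
$$(P_\eta*\mathbf 1_{[\lambda,\infty)})(x)=-\pi^{-1}\operatorname{Im}\log(\lambda-z).\tag{6.1}$$

6.1. *The smoothed counting function.*

PROPOSITION 6.1. *Under Assumption* A-1, *for every $\eta>0$,*
$$\|P_\eta*(\mathbb E\mathsf n-\mathsf n_0)\|_1\le\frac{CN\delta^2}\eta,\qquad\int\operatorname{var}\big((P_\eta*\mathsf n)(x)\big)\,dx\le\frac{CN\delta^2}\eta.$$

PROOF. *Gaussian entries.* Every pair with $v_{ab}>0$ contains one index $i\le N$. By the second expression in (5.4) and the Cauchy–Schwarz inequality,
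$$|\mathcal E_t(z)|\le2(1-t)\delta^2\sum_{i\le N}\tau\big((G_tG_t^*)_{ii}\big).$$
Each summand has integral $\pi/\eta$ with respect to $x$. By (5.5),
$$\frac d{dt}\mathbb E\,\mathbf{Tr}\log(X_t-z)=-\frac{\mathbb E\mathcal E_t(z)}{1-t}.$$
Integrating in $t$ and $x$ and using (6.1) proves the first bound for Gaussian entries.

*Replacement of a row.* Condition on all rows of $\Sigma$ except the $i$th, which we write $(\mathbf a+\mathbf y)^T$. Remove index $i$ from the symmetrized matrix, and let $B$ be the $n\times n$ block of the resulting resolvent which corresponds to the columns. Then $B^T=B$ and $\operatorname{Im}B\ge\eta B^*B$. Put
$$\alpha=z+(\mathbf a+\mathbf y)^TB(\mathbf a+\mathbf y),\qquad\alpha_0=\mathbb E_{\mathbf y}\alpha=z+\mathbf a^TB\mathbf a+\sum_jv_{ij}B_{jj}.$$
Both numbers lie in the upper half-plane.

By the Schur complement formula and (6.1), $P_\eta*\mathsf n$ equals $-\pi^{-1}\arg\alpha$ plus a quantity independent of $\mathbf y$. The branch of the argument is fixed by continuity in $z$. Assumption A-1 gives
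$$\mathbb E_{\mathbf y}|\alpha-\alpha_0|^2\le8\delta^2\|B\mathbf a\|^2+4\delta^2\sum_jv_{ij}\|Be_j\|^2\le\frac{8\delta^2}\eta\operatorname{Im}\alpha_0.$$

Let $u=\alpha/\alpha_0-1$ and $\theta=\arg\alpha-\arg\alpha_0$. Then $\theta$ is the principal argument of $1+u$, so $|\theta|\le C|u|$ and $|\theta-\operatorname{Im}u|\le C|u|^2$. Since $\mathbb E_{\mathbf y}u=0$,
$$|\mathbb E_{\mathbf y}\theta|+\mathbb E_{\mathbf y}\theta^2\le\frac{C\delta^2}\eta\operatorname{Im}\Big(-\frac1{\alpha_0}\Big).\tag{6.2}$$
The function $-1/\alpha_0$ preserves the upper half-plane and is asymptotic to $-1/z$ at infinity. It is thus the Stieltjes transform of a probability measure, and the right-hand side of (6.2) has integral $C\delta^2/\eta$ in $x$.

The value of $\alpha_0$ does not change if $\mathbf y$ is replaced by a Gaussian vector with the same variances, and that vector satisfies A-1 with $\sqrt3\,\delta$. Replacing the $N$ rows in turn reduces the first bound to the Gaussian case. The second bound follows from (6.2) and the Efron–Stein inequality over the rows. □

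6.2. *Proof of* (2.1). The kernel $k_\eta=2P_\eta-P_{2\eta}$ is a probability density with $\int|x|k_\eta(x)\,dx=C\eta$. Convolution with $k_\eta$ therefore changes $\mathsf n$, $\mathbb E\mathsf n$ and $\mathsf n_0$ by at most $CN\eta$ in $L^1$. Proposition 6.1 yields
$$\|\mathbb E\mathsf n-\mathsf n_0\|_1\le CN(\eta+\delta^2/\eta).$$

Let $\mathsf n'$ be an independent copy of $\mathsf n$. Since $\mathsf n-\mathsf n'$ is integer valued, we have pointwise
$$|\mathsf n-\mathsf n'|\le2|\mathsf n-k_\eta*\mathsf n|+2|\mathsf n'-k_\eta*\mathsf n'|+4|k_\eta*(\mathsf n-\mathsf n')|^2.$$
Indeed, if $|k_\eta*(\mathsf n-\mathsf n')|\ge\frac12|\mathsf n-\mathsf n'|$ the last term suffices, and otherwise the first two do. The variance bound in Proposition 6.1 now gives
$$\mathbb E\|\mathsf n-\mathbb E\mathsf n\|_1\le\mathbb E\|\mathsf n-\mathsf n'\|_1\le CN(\eta+\delta^2/\eta).$$
Taking $\eta=\delta$ proves (2.1).

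6.3. *Proof of* (2.2). Let $Y'_{ij}$ be the centered version of $Y_{ij}\mathbf 1_{|Y_{ij}|\le\delta}$. Denote by $v'$, $\hat\rho'$ and $\rho'$ the objects associated with $A+Y'$, and by $\epsilon$ the square root in (2.2). The matrix $Y'$ satisfies A-1 with $2\delta$. The Hoffman–Wielandt inequality gives $\mathbb EW_1(\hat\rho,\hat\rho')\le\epsilon$.

It remains to show that $W_1(\rho,\rho')\le\epsilon$. Replace $A$ by $A\otimes I_k$, and each entry of $Y$ by a $k\times k$ block of independent centered Gaussians of variance $v_{ij}/k$. The solution of the system becomes $T\otimes I_k$, so $\rho$ is unchanged. Do the same for $v'$, using the same standard Gaussians. By (2.1) and the Hoffman–Wielandt inequality, letting $k\to\infty$ gives
$$W_1(\rho,\rho')^2\le\frac1N\sum_{i,j}\Big(\sqrt{v_{ij}}-\sqrt{v'_{ij}}\Big)^2\le\epsilon^2.$$
Theorem 2.2 is proved. □

## 7. Proof of Theorem 2.4.

By Section 5.3, it suffices to prove the following statement.

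THEOREM 7.1. *Let $W$ be a real symmetric $d\times d$ matrix with zero diagonal and independent centered entries $W_{ab}$, $a<b$, of variances $v_{ab}$. Let $\lambda_1\ge\dots\ge\lambda_d$ be the eigenvalues of $H+W$. With $\nu$ as in Section 5.1, put $\gamma_k=\inf\{x:\nu((x,\infty))\le k-\frac12\}$. If the entries satisfy* A-2, *respectively* A-3, *then* (2.3), *respectively* (2.4), *holds with $\lambda_k$ in place of $s_k$.*

The statement is invariant under a common rescaling of $H$, $W$ and $\delta$. We can therefore smooth at scale one and choose $\delta$ afterward.

Let $F(x)=(1+e^{-x})^{-1}$ and $f=F'$. We have $f(x+y)\le e^{|y|}f(x)$, and each derivative of $f$ is bounded by a multiple of $f$. For a model $X$, put
$$\mathcal N(x)=\mathbf{Tr}\,F(X-x),\qquad D(x)=-\mathcal N'(x)=\mathbf{Tr}\,f(X-x)>0.$$
With $b_d=\log(100d)$, we have
$$\nu((x+b_d,\infty))-\tfrac1{100}\le\mathcal N(x)\le\nu((x-b_d,\infty))+\tfrac1{100}.\tag{7.1}$$

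7.1. *Localization.* We use the Helffer–Sjöstrand formula [11]. Fix a large absolute integer $m$ and a smooth cutoff $\vartheta$, equal to one on $[-\frac12,\frac12]$ and supported in $[-1,1]$. For $\phi\in C_c^\infty(\mathbb R)$, put
$$\tilde\phi(x+iy)=\vartheta(y)\sum_{k\le m}\phi^{(k)}(x)\frac{(iy)^k}{k!},\qquad[\phi,h]=\frac1\pi\int\bar\partial\tilde\phi(z)\,h(z)\,d^2z.$$
Then $|\bar\partial\tilde\phi|\le C\|\phi\|_{C^{m+1}}\eta^m$ and $\phi(X)=[\phi,G]$. Moreover, $[\phi,h]=0$ if $h$ is analytic near the support of $\tilde\phi$.

Fix integers $j$ and $r\ge4$, and let $I=[j-2r,j+2r]$. Define
$$p_a=\nu_a(I),\qquad p=\nu(I),\qquad\omega_a^2=\int_{|\zeta-j|\le5r}|\operatorname{Im}\zeta|^2\,w_a(\zeta)\,d^2\zeta.$$
We have $0<\omega_a\le Cr$, and Proposition 5.2 part 1 gives
$$\sum_{a,b}v_{ab}\,p_a\,\omega_b^2\le Cr^4p.\tag{7.2}$$
The function $w_a$ is subharmonic off the real axis. The mean value inequality on a disc of radius $|\operatorname{Im}\zeta|/2$ gives
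$$w_a(\zeta)\le C|\operatorname{Im}\zeta|^{-4}\omega_a^2\qquad\text{for }|\zeta-j|\le3r.\tag{7.3}$$

Let $\chi_0$ be smooth, with $\mathbf 1_{[-1,1]}\le\chi_0\le\mathbf 1_{[-2,2]}$. Put $\chi(x)=\chi_0((x-j)/r)$ and $\tilde\chi(\zeta)=\tilde\chi_0((\zeta-j)/r)$. For $z$ in the square $|\operatorname{Re}z-j|\le1$, $\eta\le1$, split the resolvent as
$$G(z)=L+R,\qquad L=\chi(X)G(z),\qquad R=(1-\chi(X))G(z).$$
The function $R$ extends analytically to $|\operatorname{Re}z-j|<2$, where $\|R\|\le1/(r-2)$. Since $\tilde\chi=1$ near the square, the Cauchy–Pompeiu formula gives
$$R=\frac1\pi\int\frac{\bar\partial\tilde\chi(\zeta)}{z-\zeta}\,G(\zeta)\,d^2\zeta.\tag{7.4}$$
The weight in (7.4) is supported in $|\zeta-j|\le3r$ and is at most $C\min(1,|\operatorname{Im}\zeta|)^m$.

We write $\lesssim$ for an inequality up to a factor $C(r/\eta)^C$. The exponents which occur do not depend on $m$, and $m$ is chosen larger than all of them.

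Let $Z$ lie on the segment $[R,G(z)]$. By Proposition 5.2, (7.3) and (7.4), the matrix $\langle Z\rangle$ is symmetric and
$$\sum_b|\langle Z\rangle_{ab}|^2\lesssim\omega_a^2,\qquad\Big\|\sum_bv_{ab}Z^\circ_{bb}\Big\|\lesssim\delta^2\Big(1+\sum_bv_{ab}\omega_b^2\Big),\tag{7.5}$$
$$\|Z_{ab}\|\lesssim\min(\omega_a,\omega_b)\qquad\text{if }\delta\le1.\tag{7.6}$$
Also $L=\Pi L\Pi$, where $\Pi=\mathbf 1_I(X)$, and $\|L\|\le1/\eta$. The Cauchy–Schwarz inequality for $\mathbf{Tr}$ then gives
$$|\tau(L_{ab}\,y)|\lesssim\sqrt{p_ap_b}\,\|y\|,\qquad y\in\mathcal A.\tag{7.7}$$

Let $g$ be $f(\cdot-x)$ or $f'(\cdot-x)$. Using a translation invariant partition of unity, write $g=\sum_jg_j$, where $g_j$ is supported in $[j-1,j+1]$ and $\|g_j\|_{C^{m+1}}\le Cf(j-x)$. Define $[g,h]=\sum_j[g_j,h]$.

LEMMA 7.2. *Fix $r$. For each $j$, suppose that the complex function $\Lambda$ is holomorphic near $R(z)$ for all $z$ in the square, and near the segment $[R,G(z)]$ for nonreal $z$. Suppose that its derivative in the direction $L$ satisfies $|\Lambda'(Z)L|\lesssim\Upsilon(j)$ on these segments. Then*
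$$|[g,\Lambda(G)]|\le Cr^C\sum_jf(j-x)\,\Upsilon(j).$$

PROOF. By analyticity, $[g_j,\Lambda(R)]=0$. On the other hand, $|\Lambda(G)-\Lambda(R)|\lesssim\Upsilon(j)$. The negative powers of $\eta$ are absorbed by $\bar\partial\tilde g_j$. □

We shall combine this lemma with the elementary bound
$$\sum_jf(j-x)\,\nu([j-2r,j+2r])\le Cre^{2r}D(x).\tag{7.8}$$

PROPOSITION 7.3. *For every $\delta>0$ and $x\in\mathbb R$,*
$$|[f(\cdot-x),\mathcal E]|\le C(\delta+\delta^2)D(x).$$

PROOF. Take $r=4$. By (5.4), $\mathcal E=\Lambda(G)$, where
$$\Lambda(Z)=\sum_{a,b}v_{ab}\big(\tau(Z^\circ_{aa}Z^\circ_{bb})+\tfrac12\langle Z\rangle_{ab}^2\big).$$
Its derivative is
$$\Lambda'(Z)L=2\sum_a\tau\Big(L_{aa}\sum_bv_{ab}Z^\circ_{bb}\Big)+\sum_{a,b}v_{ab}\,\tau(L_{ab})\langle Z\rangle_{ab}.$$
By (7.7), (7.5) and (7.2), the first sum is $\lesssim\delta^2p$. The second is
$$\lesssim\Big(\sum_{a,b}v_{ab}^2p_a\omega_b^2\Big)^{1/2}\Big(\sum_{a,b}p_b\,\omega_b^{-2}|\langle Z\rangle_{ab}|^2\Big)^{1/2}\lesssim\delta p.$$
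Lemma 7.2 and (7.8) conclude the proof. □

7.2. *Gaussian entries.* Rescale so that $\delta=\sqrt{\log d}$. Let $\mathcal N_t(x)=\mathbb E\,\mathbf{Tr}\,F(X_t-x)$. The variances in the model $X_t$ are at most $(1-t)\delta^2$. Hence (5.5) and Proposition 7.3 give
$$|\partial_t\mathcal N_t(x)|\le C\Big(\frac\delta{\sqrt{1-t}}+\delta^2\Big)\,|\partial_x\mathcal N_t(x)|.$$
The coefficient has integral $\varrho\le C\log d$ over $(0,1)$. Since $\mathcal N_t$ is decreasing in $x$, integration along characteristics yields
$$\mathcal N_0(x+\varrho)\le\mathcal N_1(x)\le\mathcal N_0(x-\varrho).\tag{7.9}$$

Each $\lambda_k$ is a $\sqrt2\,\delta$-Lipschitz function of independent standard Gaussians. Writing $\bar\lambda_k=\mathbb E\lambda_k$, we therefore have
$$\mathbb P\Big(\max_k|\lambda_k-\bar\lambda_k|>u\Big)\le2d\,e^{-u^2/(4\delta^2)}.\tag{7.10}$$
Choose $u=C\log d$ so that the right-hand side is at most $1/(100d)$. Applying (7.1) to $H+W$ gives
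$$\mathcal N_1(\bar\lambda_k-u-2b_d)\ge k-\tfrac2{100},\qquad\mathcal N_1(\bar\lambda_k+u+b_d)\le k-1+\tfrac2{100}.$$
By (7.9), and (7.1) applied to $X_0$,
$$|\bar\lambda_k-\gamma_k|\le u+3b_d+\varrho\le C\delta\sqrt{\log d}.$$
Together with (7.10), this proves (2.4).

7.3. *Replacement of one entry.* We now assume A-2 and rescale so that $\delta=1/K$. Here $K\ge1$ is an absolute constant, chosen at the end, and the constants $C$ do not depend on it. In particular $v_\beta\le1$.

Let $X$ be any model whose nonzero variances are among those of $W$. For a pair $\beta=\{a,b\}$ with $v_\beta>0$ in this model, put
$$V=V_\beta=W_{ab}J_\beta-X_\beta.$$
Then $X+V$ is the model in which this pair has become random and its variance has been set to zero. We have $\|V\|\le|W_{ab}|+2\sqrt{v_\beta}$. For any given constant $C_1$, Assumption A-2 with $K\ge C_1$ therefore gives
$$\mathbb E\big[\|V\|^2e^{C_1\|V\|}\big]\le C_2v_\beta,\tag{7.11}$$
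where $C_2$ depends only on $C_1$. We use this for finitely many absolute values of $C_1$, and take $K$ larger than all of them.

Let $\Delta_\beta(x)=\mathbf{Tr}\,F(X+V-x)-\mathcal N(x)$. In this subsection $X$ is fixed, and expectations are over $W_{ab}$.

PROPOSITION 7.4. *Fix $x\in\mathbb R$.*

1. *There are nonrandom numbers $P_\beta$ with $\sum_\beta v_\beta P_\beta^2\le CD(x)^2$ such that, for all real $y$,*
$$|\Delta_\beta(y)|+|\Delta_\beta'(y)|\le C\|V\|\,e^{C\|V\|+|y-x|}P_\beta.$$
2. $\big|\sum_\beta\mathbb E\Delta_\beta(x)\big|\le CD(x)$.

PROOF. Define
$$\Theta(Z)=\int_0^1\mathbf{Tr}\big(VZ(1+tVZ)^{-1}\big)\,dt.$$
Since $G(1+tVG)^{-1}=(X+tV-z)^{-1}$, we have
$$\Delta_\beta(y)=[f(\cdot-y),\Theta(G)],\qquad\Delta_\beta'(y)=-[f'(\cdot-y),\Theta(G)].$$

*Applicability of Lemma* 7.2. Take $r=4+\lceil2\|V\|\rceil$, so that $\|VR\|\le\frac12$. A point of the segment $[R,G(z)]$ has the form $Z=BGB$, with $B=(1-\theta\chi(X))^{1/2}$ and $0\le\theta\le1$. Hence
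$$(1+tVZ)^{-1}=1-tVB(X+tBVB-z)^{-1}B.$$
Thus $\Theta$ is holomorphic where required. Moreover, $\tilde V=(1+VZ)^{-1}V$ is supported on the rows and columns $a,b$, and $\|\tilde V\|\lesssim\|V\|$.

*Expansion.* We have
$$\Theta'(Z)L=\mathbf{Tr}(\tilde VL)=\mathbf{Tr}(VL)-\mathbf{Tr}(VZVL)+\mathbf{Tr}(VZ\tilde VZVL).\tag{7.12}$$
The last term is the derivative of the remainder
$$\mathcal R(Z)=\Theta(Z)-\mathbf{Tr}(VZ)+\tfrac12\mathbf{Tr}(VZVZ).$$
The only nonzero entries of $V$ are $(a,b)$ and $(b,a)$. Write $\bar a=b$ and $\bar b=a$. By (7.6), for $c,c'\in\{a,b\}$,
$$\|(VZV)_{cc'}\|\lesssim\|V\|^2\sqrt{\omega_{\bar c}\,\omega_{\bar c'}},\qquad\|(VZ\tilde VZV)_{cc'}\|\lesssim\|V\|^3\,\omega_{\bar c}\,\omega_{\bar c'}.$$
Put
$$P_\beta(j,r)=\sqrt{p_ap_b}+p_a\omega_b+p_b\omega_a,\qquad Q_\beta(j,r)=p_a\omega_b^2+p_b\omega_a^2.$$
Using (7.7), (7.12) and the bounds $\|V\|,\omega_a,\omega_b\le Cr$, we obtain
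$$|\Theta'(Z)L|\lesssim\|V\|P_\beta(j,r),\qquad|\mathcal R'(Z)L|\lesssim\|V\|^2Q_\beta(j,r).\tag{7.13}$$

*Summation over windows.* By (7.2),
$$\sum_\beta v_\beta P_\beta(j,r)^2\le Cr^4p^2,\qquad\sum_\beta v_\beta Q_\beta(j,r)\le Cr^4p.$$
To remove the dependence on the random integer $r$, set
$$P_\beta=\sum_{r\ge4}e^{-3r}\sum_jf(j-x)P_\beta(j,r),$$
and define $Q_\beta$ in the same way. Minkowski's inequality and (7.8) give
$$\sum_\beta v_\beta P_\beta^2\le CD(x)^2,\qquad\sum_\beta v_\beta Q_\beta\le CD(x).$$
Since $r^Ce^{3r}\le Ce^{C\|V\|}$, Lemma 7.2 and (7.13) prove part 1. Together with (7.11), they also give
$$\sum_\beta\mathbb E\,|[f(\cdot-x),\mathcal R(G)]|\le C\sum_\beta v_\beta Q_\beta\le CD(x).\tag{7.14}$$

*The first two orders.* Apply Lemma 5.1 part 4 to the model in which $X_\beta$ is multiplied by $\theta$, and differentiate at $\theta=1$. This yields
$$\mathbf{Tr}(X_\beta GX_\beta G)=2v_\beta M_{aa}M_{bb}-2\Lambda_\beta(G),$$
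where
$$\Lambda_\beta(Z)=v_\beta\Big(\tau(Z_{aa})\,\tau\big((ZX_\beta Z)_{bb}\big)+\tau(Z_{bb})\,\tau\big((ZX_\beta Z)_{aa}\big)\Big).$$
As $W_{ab}$ is centered with variance $v_\beta$, it follows that
$$\sum_\beta\mathbb E\Big[\mathbf{Tr}(V_\beta G)-\tfrac12\mathbf{Tr}(V_\beta GV_\beta G)\Big]=-\mathcal E+\sum_\beta\Lambda_\beta(G).$$

The contribution of $\mathcal E$ is at most $CD(x)$ by Proposition 7.3. For $\Lambda_\beta$, take $r=4$. By (7.6) and (7.7), the derivative of the first product is
$$\lesssim p_a\omega_b^2+\omega_a\big(\sqrt{p_ap_b}\,\omega_b+p_b\omega_a\big)\lesssim Q_\beta(j,4),$$
and the second product is symmetric. By Lemma 7.2, the $\Lambda_\beta$ contribute at most $C\sum_\beta v_\beta Q_\beta\le CD(x)$. With (7.14), this proves part 2. □

7.4. *End of the proof.* For $0<u<d$, let $x_u(X)$ be the unique solution of $\mathcal N(x)=u$. Write
$$x=x_u(X),\qquad D=D(x),\qquad h_\beta=x_u(X+V_\beta)-x.$$
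The map $X\mapsto\mathbf{Tr}\,F(X)$ is increasing, so $|h_\beta|\le\|V\|$. By the definition of $h_\beta$,
$$\int_0^{h_\beta}D(x+y)\,dy=\Delta_\beta(x+h_\beta).\tag{7.15}$$
Since $e^{-|y|}\le D(x+y)/D\le e^{|y|}$, Proposition 7.4 part 1 first gives
$$|h_\beta|\le C\|V\|e^{C\|V\|}P_\beta/D.$$
Expanding both sides of (7.15) at $x$ then gives
$$\Big|h_\beta-\frac{\Delta_\beta(x)}D\Big|+h_\beta^2\le C\|V\|^2e^{C\|V\|}\frac{P_\beta^2}{D^2}.$$
Now use $e^{\pm h}-1\le\pm h+h^2e^{|h|}$, (7.11) and both parts of Proposition 7.4. We obtain
$$\sum_\beta\mathbb E\big(e^{\pm h_\beta}-1\big)\le C.\tag{7.16}$$

Start from the model $X$ of $(H,v)$, and replace the pairs with positive variance in a uniformly random order, independent of $W$. The final operator is $H+W$. When $q$ pairs remain, (7.16) shows that the next step multiplies $e^{\pm x_u}$ by at most $1+C/q$ in conditional expectation. Therefore
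$$\mathbb E\exp\big(\pm(x_u(H+W)-x_u(X))\big)\le\prod_{q\le d^2}\Big(1+\frac Cq\Big)\le d^C.\tag{7.17}$$

For $u=k-\frac14$, (7.1) gives $\lambda_k\le x_u(H+W)+b_d$ and $\gamma_k\ge x_u(X)-b_d$. For $u=k-\frac34$, it gives $\lambda_k\ge x_u(H+W)-b_d$ and $\gamma_k\le x_u(X)+b_d$. Summing (7.17) over these $2d$ values of $u$ yields
$$\mathbb E\exp\Big(\max_k|\lambda_k-\gamma_k|\Big)\le d^C.$$
Markov's inequality and the scaling $\delta=1/K$ give (2.3). Theorems 7.1 and 2.4 are proved. □

## APPENDIX A: PROOF OF PROPOSITION 5.2

Put $\Gamma=UM$ and $\Gamma'=MU'=\Gamma(\bar z)^*$. The symmetry of $M$ gives $w_a=(M^*M)_{aa}=(MM^*)_{aa}$.

**A.1. The norm of $\Gamma$.** We claim that
$$\|\Gamma\|\le3/\eta,\qquad\|\Gamma'\|\le3/\eta.\tag{A.1}$$
Let $\xi\in\mathbb C^d\otimes\mathcal F$ be a unit vector and put $y=\Gamma\xi$, so that $y=M(\xi-\ell y)$. By (5.2) and (5.3),
$$(y,\Xi y)=\big(\xi-\ell y,P(\xi-\ell y)\big)=(\xi,P\xi)-2\operatorname{Re}(\xi,P\ell y)+(y,\mathcal S[P]y).$$
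Hence
$$\eta\|y\|^2\le\eta^{-1}+2\|P\ell y\|.$$
Since $M$ is symmetric, $\pm P$ is its entrywise imaginary part. Thus $(P^2)_{aa}\le w_a$, and $\mathcal S[P^2]\le\mathcal S[M^*M]$. By (5.3),
$$\|P\ell y\|\le\|M\ell y\|=\|M\xi-y\|\le\eta^{-1}+\|y\|.$$
The number $s=\eta\|y\|$ therefore satisfies $s^2\le3+2s$, so $s\le3$. The bound on $\Gamma'$ follows by replacing $z$ with $\bar z$.

**A.2. Proof of part 1.** We have $M\ell G=\Gamma'-G$, so $\|M\ell G\|\le4/\eta$. By (5.3), this is the operator inequality
$$\mathcal S[M^*M]\le16\,\eta^{-2}(X-z)^*(X-z).$$
Multiply on both sides by $\mathbf 1_I(X)$ and apply $\mathbf{Tr}$.

**A.3. Proof of part 2.** Expanding $(U-1)M(U'-1)$ gives
$$G^\circ=-M\ell\Gamma-\Gamma'\ell^*M+M\ell G\ell^*M.\tag{A.2}$$
Fix $a$. Let $B=\operatorname{diag}(v_{ab})_{b\le d}$ and $\varpi=\sum_bv_{ab}w_b$. Then
$$\|BM\|_{\rm HS}\le\delta\sqrt\varpi,\qquad\|MBM\|\le\varpi.$$
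We apply the map $Z\mapsto\sum_bv_{ab}Z_{bb}$ to each term of (A.2).

For the first term, the result is, up to sign,
$$\sum_{b,c}\sqrt{v_{cb}}\,l_{cb}\,(\Gamma BM)_{bc}.$$
The $l_{cb}$ have orthogonal ranges. For a unit vector $h\in\mathcal F$, the squared norm of the image of $h$ is thus at most
$$\delta^2\sum_c\|\Gamma(BMe_c\otimes h)\|^2\le9\delta^4\varpi/\eta^2.$$
The second term gives the adjoint of the same expression at $\bar z$, and obeys the same bound.

The third term gives $\mathbf r\,((MBM)^T\otimes G)\,\mathbf r^*$, where $\mathbf r$ is the row with entries $\sqrt{v_{cb}}\,l_{cb}$, indexed by $(c,b)$. As $\|\mathbf r\|\le\delta$, its norm is at most $\delta^2\varpi/\eta$.

The total is at most $\delta^2\eta^{-1}(6\sqrt\varpi+\varpi)\le4\delta^2\eta^{-1}(1+\varpi)$.

**A.4. Proof of part 3.** We view a vector $u\in\mathbb C^d$ as the operator $h\mapsto u\otimes h$. Let $\mu$ be the supremum of $\|x^*(1-U)u\|$ over unit vectors $x,u\in\mathbb C^d$, and put $\kappa=\delta^2/\eta^2$. We first show that
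$$\mu\le\sqrt\kappa+2\kappa.\tag{A.3}$$

Fix $x$. Let $Z=\langle G^*xx^*G\rangle$ and $B=\mathcal S[Z]$. We have $Z\ge0$ and $\operatorname{Tr}Z=x^*\langle GG^*\rangle x\le\eta^{-2}$, so $0\le B\le\kappa$. Lemma 5.1 part 2 gives $Z=M^*(xx^*+B)M$.

For unit vectors $u$ and $h$, put
$$y=U(u\otimes h),\qquad y'=M\ell y=(1-U)(u\otimes h).$$
By (5.3),
$$(y,By)=(\ell y,Z\ell y)=\|x^*y'\|^2+(y',By').$$
Substituting $y=u\otimes h-y'$ on the left gives
$$\|x^*y'\|^2=(u,Bu)-2\operatorname{Re}(Bu\otimes h,y')\le\kappa+2\kappa\mu.$$
Hence $\mu^2\le\kappa+2\kappa\mu$, which proves (A.3).

Next, $\sum_{b,c}\|l_{cb}^*h\|^2\le\|h\|^2$, so the Cauchy–Schwarz inequality gives $\|\ell^*u\|\le\delta\|u\|$ for every $u\in\mathbb C^d$. Since $G=UM-G\ell^*M$, taking $u=Me_b$ yields
$$\|G_{ab}\|\le\|e_a^*Uu\|+\|G\|\,\|\ell^*u\|\le(1+\mu+\delta/\eta)\sqrt{w_b}\le2(1+\delta/\eta)^2\sqrt{w_b}.$$
The bound with $w_a$ follows from $G_{ab}(z)=G_{ba}(\bar z)^*$ and $w_a(\bar z)=w_a(z)$. □

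## APPENDIX B: PROOF OF THEOREM 4.1

With the notation of Section 6, integration by parts gives
$$2N(\mathcal I-\bar{\mathcal I})=-\int\frac{2x}{x^2+\sigma^2}\,(\mathbb E\mathsf n-\mathsf n_0)(x)\,dx.$$
The function $2x/(x^2+\sigma^2)$ equals $P_{\sigma/2}*g$, where $g(x)=2x/(x^2+\sigma^2/4)$ and $|g|\le2/\sigma$. By Proposition 6.1 with $\eta=\sigma/2$,
$$2N|\mathcal I-\bar{\mathcal I}|\le\frac2\sigma\,\|P_{\sigma/2}*(\mathbb E\mathsf n-\mathsf n_0)\|_1\le\frac{CN\delta^2}{\sigma^2}.\qquad\square$$
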